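\documentclass{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bA}{{\mathfrak A}}
\newcommand{\bB}{{\mathfrak B}}
\newcommand{\bH}{{\mathfrak H}}
\newcommand{\bZ}{{\mathfrak Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SDj}{\ensuremath{\mathrm{SD}(\vee)}}
\newcommand{\SDm}{\ensuremath{\mathrm{SD}(\wedge)}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Csp}{CSP}
\DeclareMathOperator{\QKK}{QKK}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{definition}{section}

\begin{document}

\title{Robust constraint satisfaction with polynomial loss classified}
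\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the constraint satisfaction problem of a finite structure has a robust algorithm with \emph{polynomial loss} whenever the structure has a Kearnes--Kiss chain of polymorphisms: if all but an $\eps$-fraction of the constraints can be satisfied, then the algorithm satisfies all but an $O(\eps^{1/k})$-fraction. Under the Unique Games Conjecture this minor condition is known to be necessary, so the result settles the problem of characterising polynomial loss. We also show that every problem of bounded width has loss $O(1/\log(1/\eps))$, which matches the known lower bound. Together these results give a trichotomy. The optimal loss is constant if the structure primitively positively constructs linear equations over a finite field; otherwise, it is of order $1/\log(1/\eps)$ if the structure primitively positively constructs Horn-3SAT; and in all other cases it is polynomial.
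\end{abstract}

\section{Introduction}
Zwick~\cite{Zwick} initiated the study of algorithms for constraint satisfaction problems whose input is only \emph{almost} satisfiable. An algorithm has \emph{loss $g$} if, on every instance in which all but an $\eps$-fraction of the constraints can be satisfied, it satisfies all but a $g(\eps)$-fraction. It is called \emph{robust} if $g(\eps)$ tends to $0$ with $\eps$. The three classical tractable Boolean problems behave in three different ways. For 2SAT one can achieve the loss $O(\sqrt{\eps})$~\cite{CMM}. For Horn-3SAT one can achieve $O(1/\log(1/\eps))$~\cite{Zwick}, and Guruswami and Zhou~\cite{GZ} showed that this is optimal under Khot's Unique Games Conjecture~\cite{Khot}. For linear equations over a finite field, robust satisfaction is NP-hard by a theorem of H{\aa}stad~\cite{Hastad}.

For a general finite structure $\bB$, the complexity of $\Csp(\bB)$ is governed by the \emph{minor conditions} that hold in the polymorphism clone of $\bB$, or equivalently by the structures that have a \emph{primitive positive (pp) construction} in $\bB$~\cite{wonderland}. The dichotomy theorem of Bulatov~\cite{Bulatov} and Zhuk~\cite{Zhuk} locates the border between P and NP-hard in the resulting order. Finer algorithmic distinctions are a principal motivation for investigating this order further; see Bodirsky, Vucaj, and Zhuk~\cite{BVZ}, who determined it for the clones of self-dual operations on three elements.

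Barto and Kozik~\cite{BKrobust} found the border for robust satisfiability. If $\bB$ does not pp-construct linear equations, that is, if $\bB$ has \emph{bounded width}, then $\Csp(\bB)$ has a robust algorithm with loss
\[O\big(\log\log(1/\eps)/\log(1/\eps)\big).\]
Such a guarantee is of use only if $\eps$ is exponentially small in the reciprocal of the error that one is willing to accept. One would therefore like to know which problems have \emph{polynomial loss}, i.e., loss $O(\eps^{1/k})$ for some $k$. Dalmau and Krokhin~\cite{DKrobust} showed that both hardness results mentioned above transfer to the structures that can simulate the respective problem. The remaining structures are those whose core has a polymorphism algebra that generates a \emph{congruence join-semidistributive} (\SDj) variety, and the question is whether all of them have polynomial loss~\cite{DKrobust,DKKMMO}. The answer was known to be positive for certain structures with tree duality~\cite{KOTYZ,DKrobust}, and, by a theorem of Dalmau, Kozik, Krokhin, Makarychev, Makarychev, and Opr\v{s}al~\cite{DKKMMO}, for structures with a near unanimity polymorphism. Already on three elements there are \SDj\ structures of neither kind (Section~\ref{sect:concl}).

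Our main result is a positive answer for all finite structures (Theorem~\ref{thm:poly}). We also remove the factor $\log\log(1/\eps)$ from the bound of Barto and Kozik (Theorem~\ref{thm:log}). Both results are unconditional. Combined with the known lower bounds, they show that the three Boolean examples already exhibit all three types of behaviour that occur over finite domains (Theorem~\ref{thm:main}); see Figure~\ref{fig:pict}.

\begin{figure}
\centering
\begin{tabular}{l|ll}
$\bB$ pp-constructs & Algebraic condition & Loss \\ \hline
neither linear equations nor Horn-3SAT & \SDj & $O(\eps^{1/k})$ \\
Horn-3SAT, but not linear equations & \SDm, not \SDj & $\Theta(1/\log(1/\eps))$ \\
linear equations & not \SDm & $\Theta(1)$
\end{tabular}
\caption{The loss for $\Csp(\bB)$. The lower bounds are conditional; see Theorem~\ref{thm:main}.}
\label{fig:pict}
\end{figure}

Our algorithm solves a semidefinite program and deletes a small set of constraints. What remains carries a chain of \emph{layers}, each of which is consistent relative to the previous one. The loss is polynomial as long as the number of layers is bounded, and the central statement of this article is that over an \SDj\ algebra a bounded number of layers guarantees a solution (Theorem~\ref{thm:layers}).

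Several ideas come from earlier work. Rounding by thresholds and random projections, followed by an appeal to a consistency theorem, is the method of~\cite{BKrobust}. A bounded chain of thresholds was used in~\cite{DKKMMO}, and our consistency condition is modelled on the Prague instances of~\cite{BKwidth}. We apply Kozik's theorem on $pq$-consistency~\cite{Kozik} as a black box. The induction on the size of the lists in Section~\ref{sect:fixing} is inspired by~\cite{DKmaj,BKW}. These two articles and~\cite{DKKMMO} depend on the fact that relations preserved by a near unanimity operation are determined by their projections of bounded arity. This fails for \SDj\ algebras, and Section~\ref{sect:algebra} provides a substitute.

\section{Preliminaries}
All structures and algebras in this article are finite, and structures have finite relational signatures. We write $\bB$ for a structure, $\mathbf B$ for an algebra, and $B$ for the domain of either. Constants hidden in $O(\cdot)$ depend only on the structures under consideration.

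\subsection{Robust Algorithms}
An \emph{instance} over a set $B$ consists of a finite set $V$ of variables and a finite set of \emph{constraints} $C = ((x_1,\dots,x_n),R_C)$, where $n \geq 1$, $x_1,\dots,x_n \in V$, and $R_C \subseteq B^n$. The tuple $(x_1,\dots,x_n)$ is the \emph{scope} of $C$; it may contain repetitions. A map $s \colon V \to B$ \emph{satisfies} $C$ if $(s(x_1),\dots,s(x_n)) \in R_C$, and it is a \emph{solution} if it satisfies all constraints.

In an instance of $\Csp(\bB)$ every $R_C$ is a relation of $\bB$, and the constraints carry positive rational weights $\omega_C$ with sum $1$. We say that $\Csp(\bB)$ \emph{has loss $g$} if there is a randomised polynomial-time algorithm with the following property for every $\eps$. If the input has an assignment that violates constraints of total weight at most $\eps$, then the algorithm outputs an assignment that violates constraints of expected total weight at most $g(\eps)$. The number $\eps$ is not part of the input.

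\subsection{Polymorphism Clones and Minor Conditions}
We use the standard notions of polymorphism clone $\Pol(\bB)$, minor-preserving map, and pp-construction; see~\cite{wonderland,BVZ}. A structure $\bB$ pp-constructs $\bA$ if and only if there is a minor-preserving map from $\Pol(\bB)$ to $\Pol(\bA)$~\cite{wonderland}. Replacing $\bB$ by its core affects neither the structures that it pp-constructs nor the loss of its CSP.

An algebra is called \SDj\ if the congruence lattices in the variety that it generates satisfy
\begin{equation}\label{eq:sd}
\alpha \vee \beta = \alpha \vee \gamma \quad \Rightarrow \quad \alpha \vee \beta = \alpha \vee (\beta \wedge \gamma),
\end{equation}
and it is called \SDm\ if they satisfy the dual implication. Every \SDj\ algebra is \SDm~\cite{HM}. The \emph{quasi Kearnes--Kiss condition} $\QKK(n)$ is the minor condition
\begin{align*}
d_0(x,y,z) & \approx d_0(x,x,x), & d_n(x,y,z) & \approx d_n(z,z,z), \\
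d_i(x,y,y) & \approx d_{i+1}(x,y,y), & d_i(x,y,x) & \approx d_{i+1}(x,y,x) && \text{for even } i<n, \\
d_i(x,x,y) & \approx d_{i+1}(x,x,y) &&&& \text{for odd } i<n.
\end{align*}
Let $\bH := (\{0,1\}; \{0,1\}^3 \setminus \{(1,1,0)\}, \{0\},\{1\})$ be the structure for Horn-3SAT. For a prime $p$, let $\bZ_p$ be the structure on ${\mathbb Z}_p$ whose relations are defined by the equations $a_1x+a_2y+a_3z=c$ with $a_1a_2a_3 \neq 0$.

\begin{theorem}[\cite{HM,KK,LT}; see~\cite{trees} for the formulation with pp-constructions]\label{thm:known}
Let $\bB$ be a core and let $\mathbf B$ be the algebra of its idempotent polymorphisms. Then $\mathbf B$ is \SDm\ if and only if $\bB$ pp-constructs none of the structures $\bZ_p$. Moreover, the following are equivalent.
\begin{enumerate}
\item $\mathbf B$ is \SDj.
\item $\Pol(\bB)$ satisfies $\QKK(n)$ for some $n$.
\item $\bB$ pp-constructs neither $\bH$ nor any of the structures $\bZ_p$.
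\end{enumerate}
\end{theorem}

If $\mathbf B$ is \SDm, then one can decide in polynomial time whether an instance of $\Csp(\bB)$ has a solution, and find one if it exists~\cite{BKwidth}.

\subsection{Walks}
We write $\pr_i(R) := \{t_i \mid t \in R\}$ and $\pr_{i,i'}(R) := \{(t_i,t_{i'}) \mid t \in R\}$. Fix an instance. If $C$ has scope $(x_1,\dots,x_n)$ and $i,i' \in \{1,\dots,n\}$, possibly equal, then $(C,i,i')$ is a \emph{step} from $x_i$ to $x_{i'}$. A \emph{walk} is a sequence of steps, each of which starts where the previous one ends. There is an empty walk at every variable. Walks can be reversed and concatenated; we write $p+q$ for concatenation and $np$ for the $n$-fold repetition of a closed walk $p$.

A \emph{system} consists of non-empty sets $D_x \subseteq B$, one for each variable, and relations $R'_C \subseteq R_C \cap (D_{x_1} \times \dots \times D_{x_n})$, one for each constraint $C$, where $(x_1,\dots,x_n)$ is the scope of $C$. Consider a walk through the variables $y_0,\dots,y_n$ with steps $(C_l,i_l,i'_l)$. A \emph{realisation from $a_0$ to $a_n$} of this walk in the system is a sequence $a_0,\dots,a_n$ with $a_l \in D_{y_l}$ and $(a_{l-1},a_l) \in \pr_{i_l,i'_l}(R'_{C_l})$ for all $l$. The system is a \emph{$pq$-system} if
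\begin{itemize}
\item $\pr_i(R'_C) = D_{x_i}$ for every constraint $C$ and every position $i$, and
\item for every variable $x$, all closed walks $p,q$ at $x$, and every $a \in D_x$, there is an $n$ such that $n(p+q)+p$ has a realisation from $a$ to $a$.
\end{itemize}

\begin{theorem}[Kozik~\cite{Kozik}]\label{thm:pq}
Let $\mathbf B$ be an idempotent \SDm\ algebra. Suppose that an instance has a $pq$-system in which all $D_x$ and $R'_C$ are subuniverses of powers of $\mathbf B$. Then the instance has a solution $s$ with $s(x) \in D_x$ for all $x$.
\end{theorem}

Repetitions in scopes do not matter here: replacing each occurrence of a variable by a new copy, joined to the original by an equality constraint, preserves the hypotheses.

\section{A property of join-semidistributive algebras}
\label{sect:algebra}
The goal of this section is Proposition~\ref{prop:fans}. Apart from this proposition, the rest of the article only uses that \SDj\ algebras are \SDm.

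\subsection{Relations with a Neutral Element}
The following lemma yields a directed form of the Kearnes--Kiss condition, in the spirit of the directed J\'onsson terms of~\cite{KKMM}. If $R \subseteq A^3$, we call $H \subseteq A$ \emph{$R$-closed} if $(a,b,c) \in R$ and $a,b \in H$ imply $c \in H$.

\begin{lemma}\label{lem:neutral}
Let $\mathbf A$ be an idempotent \SDj\ algebra, let $0 \in A$, and let $R \leq {\mathbf A}^3$ contain $(a,0,a)$ and $(0,a,a)$ for every $a \in A$. Then $A$ is the only $R$-closed set that contains $0$.
\end{lemma}

\begin{proof}
Let $({\mathbf A},0,R,H)$ be a counterexample with $|A|$ minimal, so $H \neq A$ is $R$-closed and contains $0$. By minimality,
\begin{center}
$(*)$ \quad every subuniverse that contains $0$ and an element outside $H$ equals $A$.
\end{center}
Replacing $R$ by $\{(a,b,c) \in R \mid (b,a,c) \in R\}$, we may assume that $R$ is symmetric in its first two coordinates. We may also assume that $H$ is the least $R$-closed set containing $0$. Then $H$ is a subuniverse, because it is the union of the increasing chain given by $H_0 := \{0\}$ and $H_{i+1} := \pr_3(R \cap (H_i \times H_i \times A))$.

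\medskip\noindent
\textbf{Claim 1.} There is a counterexample on $\mathbf A$ in which $|H|=1$.

The relation $\{(a,a') \mid (a,h,a') \in R \text{ for some } h \in H\}$ is a reflexive subuniverse of ${\mathbf A}^2$. Its transitive closure $\preceq$ is therefore a compatible quasi-order, and $H$ is upward closed. The equivalence relation associated with $\preceq$ is a congruence and $H$ is a union of its classes, so the quotient is again a counterexample. Hence, $\preceq$ is a partial order. Choose $c$ minimal in $A \setminus H$ and $e$ maximal in $H$.

The subuniverse $\{a \mid \exists a' \, (a',a,c) \in R\}$ contains $0$ and $c$. By $(*)$, there is an $a'$ with $(a',e,c) \in R$. Then $a' \notin H$ and $a' \preceq c$, so $a'=c$. Thus, $(c,e,c),(e,c,c) \in R$. The subuniverse $\{a \mid \exists a' \, (e,a,a') \in R\}$ now contains $0$ and $c$ as well, so there is an $a'$ with $(e,e,a') \in R$. Every such $a'$ satisfies $e \preceq a'$ and hence equals $e$. So $\{e\}$ is $R$-closed, and the subuniverse $A' := \{a \mid (a,e,a) \in R\}$ contains $e$ and $c$. Restricting $R$ to $A'$, with $e$ in the role of $0$, we obtain a counterexample. By minimality $A'=A$, which proves the claim.

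\medskip
From now on $H=\{0\}$; note that $(*)$ holds for this counterexample too. Fix $c \neq 0$ and let ${\mathbf S} \leq {\mathbf A}^3$ be generated by $(0,0,0)$, $(c,0,c)$, and $(0,c,c)$. Then $S \subseteq R$.

\medskip\noindent
\textbf{Claim 2.} No tuple in $S$ has exactly two entries equal to $0$.

Let $c' \neq 0$. We have $(0,0,c') \notin S$ since $\{0\}$ is $R$-closed. Suppose that $(0,c',0) \in S$. By $(*)$, the elements $0$ and $c'$ generate $\mathbf A$, so $(0,c,0) \in S$. Hence, there is a term operation $d$ with $d(0,c,0)=0$, $d(0,0,c)=c$, and $d(0,c,c)=0$. Applying $d$ to $(0,0,0)$, $(0,c,0)$, and $(0,c,c)$ gives
\[
\begin{pmatrix} d(0,0,0) \\ d(0,c,c) \\ d(0,0,c) \end{pmatrix} =
\begin{pmatrix} 0 \\ 0 \\ c \end{pmatrix} \in S,
\]
a contradiction. The case $(c',0,0) \in S$ is symmetric.

\medskip
Let $\eta_1,\eta_2,\eta_3$ be the kernels of the three projections of $\mathbf S$, and let $\delta$ be the join of their three pairwise meets. By Claim~2, $\{(0,0,0)\}$ is a class of $\delta$. On the other hand, any two of the kernels connect the three generators. Since congruence classes of an idempotent algebra are subuniverses, the join of any two kernels is the full congruence $1$. By~(\ref{eq:sd}) we get $\eta_1 \vee (\eta_2 \wedge \eta_3) = 1$, and so $\delta \vee \eta_1 = 1$. In the same way $\delta \vee \eta_2 = 1$. Another application of~(\ref{eq:sd}) gives $\delta = \delta \vee (\eta_1 \wedge \eta_2) = 1$, a contradiction.
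\end{proof}

\begin{corollary}\label{cor:terms}
Let $\mathbf A$ be an idempotent \SDj\ algebra. Let $T$ be a set of binary term operations of $\mathbf A$ that contains the first projection but not the second. Then there is a ternary term operation $d$ such that $d(x,y,x)$ and $d(x,x,y)$ belong to $T$, and $d(x,y,y)$ does not.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:neutral} to the algebra of binary term operations of $\mathbf A$. Take the first projection for $0$, and let $R$ be the set of all triples $(d(x,y,x),d(x,x,y),d(x,y,y))$.
\end{proof}

\subsection{Fans}
\begin{definition}
Let ${\mathbf D},{\mathbf D}_1,\dots,{\mathbf D}_n$ be algebras of the same signature, where $n \geq 0$. A subuniverse $Q$ of ${\mathbf D} \times {\mathbf D}_1 \times \dots \times {\mathbf D}_n$, with coordinates $0,\dots,n$, is a \emph{fan with base $(b,b_1,\dots,b_n)$} if
\[(b,b_1,\dots,b_n) \in Q, \qquad \pr_0(Q) = D, \qquad D \times \{b_i\} \subseteq \pr_{0,i}(Q) \text{ for all } i \geq 1.\]
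For $H_i \subseteq D_i$ we write $Q[H_1,\dots,H_n] := \pr_0(Q \cap (D \times H_1 \times \dots \times H_n))$.
\end{definition}

Thus, fixing any single coordinate $i \geq 1$ to its base value does not restrict coordinate $0$.

\begin{lemma}\label{lem:fan}
Let $\mathbf A$ be an idempotent \SDj\ algebra, let $0 \in H \subseteq A$, and let $Q \leq {\mathbf A}^{1+n}$ be a fan with base $\bar 0 := (0,\dots,0)$. If $Q[H,\dots,H] \subseteq H$, then $H=A$.
\end{lemma}

\begin{proof}
Take a counterexample with $|A|$ minimal. We may replace $H$ by the union of the increasing chain of subuniverses $H_0 := \{0\}$, $H_{i+1} := Q[H_i,\dots,H_i]$. We apply Corollary~\ref{cor:terms} to the set of binary term operations $f$ with $f(0,A) \subseteq H$. This gives a term operation $d$ such that, for $t(x,y) := d(x,y,y)$,
\[ d(0,A,0) \subseteq H, \qquad d(0,0,A) \subseteq H, \qquad t(0,A) \not\subseteq H. \]

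\noindent
\textbf{Claim 1.} The set $t(0,A)$ generates $\mathbf A$.

Let $A'$ be the subuniverse that it generates, and let $Q' := Q \cap (A')^{1+n}$. We have $0 \in A'$, and $t(\bar 0,u) \in Q'$ for every $u \in Q$. Therefore, the subuniverses $\pr_0(Q')$ and $\{a \mid (a,0) \in \pr_{0,i}(Q')\}$ contain $t(0,A)$ and thus equal $A'$. So $Q'$ is a fan, and together with $H \cap A'$ it is a counterexample. Hence, $A'=A$.

\medskip\noindent
\textbf{Claim 2.} $d(0,H,A) \subseteq H$.

We show $d(0,H_i,A) \subseteq H$ by induction on $i$. The case $i=0$ holds by the choice of $d$. Let $h \in H_{i+1}$ and $a \in A$. Choose $u \in Q \cap (\{h\} \times H_i^n)$ and $u' \in Q$ with $u'_0=a$. The entries of $d(\bar 0,u,u') \in Q$ at the coordinates $1,\dots,n$ lie in $H$. Hence, so does the entry $d(0,h,a)$ at coordinate $0$.

\medskip
Let $Z_i := Q[H,\dots,H,A,\dots,A]$ with $i$ occurrences of $H$. Then $Z_0=A$. Suppose that $Z_i=A$ and $i<n$, and let $a \in A$. Choose $u,u' \in Q$ with $u_0=u'_0=a$, with $u_1,\dots,u_i \in H$, and with $u'_{i+1}=0$. By Claim~2 and since $d(0,A,0) \subseteq H$, the tuple $d(\bar 0,u,u')$ shows that $t(0,a) \in Z_{i+1}$. As $Z_{i+1}$ is a subuniverse, Claim~1 gives $Z_{i+1}=A$. We conclude that $A = Z_n \subseteq H$, a contradiction.
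\end{proof}

Now fix an idempotent algebra $\mathbf B$. A \emph{pointed subuniverse} is a pair $(D,b)$ where $D$ is a subuniverse of $\mathbf B$ and $b \in D$. We define
\begin{align}
E_0(D,b) & := \{b\}, \nonumber \\
E_{j+1}(D,b) & := \bigcap_Q Q[E_j(D_1,b_1),\dots,E_j(D_n,b_n)]. \label{eq:E}
\end{align}
The intersection ranges over all $n \geq 0$, all pointed subuniverses $(D_i,b_i)$, and all fans $Q \subseteq D \times D_1 \times \dots \times D_n$ with base $(b,b_1,\dots,b_n)$.

\begin{proposition}\label{prop:fans}
If $\mathbf B$ is \SDj, then there is an $m$ such that $E_m(D,b)=D$ for every pointed subuniverse $(D,b)$.
\end{proposition}

\begin{proof}
We have $b \in E_1(D,b)$, so by induction the sets $E_j(D,b)$ increase with $j$. Choose $m$ with $E_m=E_{m+1}$. If finitely many fans at $(D,b)$ are joined by identifying their coordinates $0$, then the result is again a fan. Since $D$ is finite, the intersection that defines $E_{m+1}(D,b)$ is therefore attained by a single fan $Q_{D,b}$.

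Let $\mathbf A$ be the product of the algebras $\mathbf D$ over all pointed subuniverses $(D,b)$. Let $0 \in A$ have the entry $b$ at $(D,b)$, and let $H := \prod E_m(D,b)$. We define a relation $Q$ on $A$ with one coordinate $z$, and one further coordinate $y_{D,b,i}$ for every $(D,b)$ and every coordinate $i \geq 1$ of $Q_{D,b}$. A tuple belongs to $Q$ if for every $(D,b)$
\[ \big(z(D,b),\, y_{D,b,1}(D_1,b_1),\dots,y_{D,b,n}(D_n,b_n)\big) \in Q_{D,b}, \]
where $(D_1,b_1),\dots,(D_n,b_n)$ are the pointed subuniverses belonging to $Q_{D,b}$. These conditions involve pairwise disjoint sets of entries, and they involve only one entry of each $y_{D,b,i}$. Hence, $Q$ is a fan with base $(0,\dots,0)$, and $Q[H,\dots,H] \subseteq H$. By Lemma~\ref{lem:fan}, $H=A$.
\end{proof}

\section{Layered Instances}
Throughout this section, $I$ is an instance over $B$ with variable set $V$, and
\[ n_0 := 2^{|B|}, \qquad M := 4n_0+8. \]

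\begin{definition}\label{def:layers}
The instance $I$ is \emph{$N$-layered} if it has systems $(D^j_x,R^j_C)$ for $j \in \{0,\dots,N\}$, called \emph{layers}, such that for every $j<N$ we have $D^{j+1}_x \subseteq D^j_x$ and $R^{j+1}_C \subseteq R^j_C$, and the following hold.
\begin{itemize}
\item[(L1)] If $a \in D^{j+1}_x$, then every walk that starts at $x$ has a realisation in layer $j$ that starts at $a$.
\item[(L2)] Let $p$ and $r$ be closed walks at the same variable such that every step of $p$ occurs in $r$. If $p$ has a realisation from $a$ to $b$ in layer $j+1$, then $n_0r$ has a realisation from $b$ to $a$ in layer $j$.
\end{itemize}
\end{definition}

The sets in the layers are not required to be subuniverses. We say that $I$ is an instance \emph{over $\mathbf B$} if every $R_C$ is a subuniverse of a power of $\mathbf B$.

\begin{theorem}\label{thm:layers}
For every idempotent \SDj\ algebra $\mathbf B$ there is an $N$ such that every $N$-layered instance over $\mathbf B$ has a solution.
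\end{theorem}

We define a hierarchy of auxiliary instances, called patterns. We first show that the layers provide solutions of all patterns of bounded rank, and then that these solutions suffice to solve $I$.

\subsection{Patterns}
A pattern is an instance whose variables we call \emph{vertices}. Every vertex lies \emph{over} a variable of $I$, and every constraint is a copy of a constraint of $I$. In the constructions below we start from disjoint copies of the given patterns, and we only identify vertices that lie over the same variable. A \emph{link} is a pattern with two distinguished vertices, possibly equal, which are called its \emph{entry} and its \emph{exit}.

\begin{definition}
A \emph{pattern of rank $0$} is a single vertex without constraints, or a single constraint $((u_1,\dots,u_n),R_C)$, where $C$ is a constraint of $I$ with scope $(x_1,\dots,x_n)$ and the $u_i$ are pairwise distinct vertices over the $x_i$. A \emph{pattern of rank $k+1$} is obtained from patterns of rank $k$ in one of the following ways.
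\begin{itemize}
\item \emph{Star.} Take $P_0,P_1,\dots,P_n$, where $n \geq 0$. For each $i \geq 1$, identify one vertex of $P_i$ with a vertex of $P_0$.
\item \emph{Chain.} Take a non-empty sequence of links, and identify the exit of each link with the entry of the next.
\item \emph{Necklace.} Take two non-empty sequences of links $\mathbf p$ and $\mathbf q$, each of which forms a chain that begins and ends over the same variable $x$. Form the chain of the sequence $({\mathbf p}{\mathbf q})^M{\mathbf p}$, and identify its first entry with its last exit. The resulting vertex is the \emph{clasp}.
\end{itemize}
\end{definition}

A pattern of rank $k$ is also a pattern of rank $k+1$. Every walk in a pattern lies over a walk in $I$, and by a realisation of the former we mean a realisation of the latter. A \emph{solution in layer $j$} of a pattern maps each vertex over $x$ into $D^j_x$, and the scope of each copy of $C$ into $R^j_C$. Let $c_0 := 1$ and $c_{k+1} := 3c_k+2$.

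The next lemma says that, between two of its vertices, a pattern is no more restrictive than a single walk in a higher layer. This is the reason why only periodic cycles are allowed in patterns.

\begin{lemma}\label{lem:two}
Let $I$ be $N$-layered, let $P$ be a pattern of rank $k$, and let $u,v$ be vertices of $P$. Then there is a walk $w(P,u,v)$ in $P$ from $u$ to $v$, empty if $u=v$, with the following property for all $j \geq 0$ with $j+c_k \leq N$. If the walk has a realisation from $a$ to $b$ in layer $j+c_k$, then $P$ has a solution in layer $j$ that maps $u$ to $a$ and $v$ to $b$.
\end{lemma}

\begin{proof}
The statement is symmetric in $u$ and $v$. For $u=v$ it says that every value in layer $j+c_k$ extends to a solution in layer $j$.

We use induction on $k$. For a single vertex there is nothing to prove. For a single constraint and $u \neq v$, take the step from $u$ to $v$. For $u=v$, apply (L1) to a step of the form $(C,i,i)$.

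Now let $P$ have rank $k+1$, and put $c := c_k$. We refer to the patterns from which $P$ is built as \emph{pieces}. Choose a piece containing $u$ and a piece containing $v$; if $u=v$, use the same vertex of the same piece. Let $\Sigma$ be a shortest sequence of adjacent pieces that leads from the first piece to the second. Here, in a star $P_0$ is adjacent to the other pieces, and in a chain or a necklace consecutive links are adjacent. Exchanging $u$ and $v$ if necessary, we assume that in the latter two cases $\Sigma$ runs forwards.

Let $w(P,u,v)$ be the concatenation of the walks that the inductive assumption provides in the pieces of $\Sigma$, from $u$ via the identified vertices to $v$. Given a realisation of it from $a$ to $b$ in layer $j+3c+2$, the inductive assumption yields solutions of the pieces of $\Sigma$ in layer $j+2c+2$. They agree at the identified vertices, and they map $u$ to $a$ and $v$ to $b$. It remains to solve the other pieces.

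\medskip\noindent
\textbf{Case 1.} $P$ is a star. If $P_0$ is not in $\Sigma$, then $\Sigma$ consists of a single piece, and we extend the value of the vertex that it shares with $P_0$ to a solution of $P_0$ in layer $j+c$. In either case, we then extend from $P_0$ to each remaining piece in layer $j$.

\medskip
In the other two cases, assign to each link the walk from its entry to its exit given by the inductive assumption, using the same walk for all copies of a link. It suffices to realise the walks of the links outside $\Sigma$ in layer $j+c$, with matching values at all identified vertices. Indeed, the inductive assumption then solves these links in layer $j$. Let $a'$ and $b'$ be the values that have been assigned to the first entry and the last exit of $\Sigma$.

\medskip\noindent
\textbf{Case 2.} $P$ is a chain. Apply (L1) to $b'$ and the part of the chain after $\Sigma$, and to $a'$ and the reverse of the part before $\Sigma$.

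\medskip\noindent
\textbf{Case 3.} $P$ is a necklace. Let $\ell$ be the number of links in ${\mathbf p}{\mathbf q}$, and let $r$ be the closed walk in $I$ determined by the walks of these links. The necklace has $n \geq M\ell$ links, of which at most $n/2+1$ belong to $\Sigma$. The others form at most two intervals of the sequence $({\mathbf p}{\mathbf q})^M{\mathbf p}$. One of these intervals has at least $n/4-1/2 \geq (n_0+1)\ell$ links, and so it contains $n_0$ consecutive copies of ${\mathbf p}{\mathbf q}$. The walk that we have to realise from $b'$ to $a'$ is therefore of the form $r_1+n_0r+r_2$.

Let $r_0$ be the concatenation of the walks of the links in $\Sigma$. The solutions of these links realise $r_0$ from $a'$ to $b'$ in layer $j+c+2$. By (L1), in layer $j+c+1$ we can realise $r_1$ from $b'$ to some $b''$, and $r_2$ from some $a''$ to $a'$. Hence, the closed walk $r_2+r_0+r_1$ has a realisation from $a''$ to $b''$ in layer $j+c+1$, and all its steps occur in $r$. By (L2), the walk $n_0r$ has a realisation from $b''$ to $a''$ in layer $j+c$. Together with the realisations of $r_1$ and $r_2$, this is what we need.
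\end{proof}

\subsection{Fixing Variables}
\label{sect:fixing}
Let $\mathbf B$ be an idempotent \SDj\ algebra and let $I$ be an instance over $\mathbf B$. A \emph{list assignment} $L$ gives a subuniverse $L_x$ of $\mathbf B$ to each $x \in V$. An \emph{$L$-solution} of a pattern is a solution that maps each vertex over $x$ into $L_x$. The $L$-solutions of a pattern form a subuniverse of a power of $\mathbf B$. We call $L$ \emph{$k$-consistent} if every pattern of rank $k$ has an $L$-solution; in particular, all lists are then non-empty.

For $X \subseteq V$ and $\sigma \in \prod_{x \in X} L_x$, let $L[\sigma]$ be obtained from $L$ by replacing $L_x$ with $\{\sigma(x)\}$ for all $x \in X$. By idempotence, this is again a list assignment.

\begin{proposition}\label{prop:fix}
For all $\rho \geq 1$ and $k \geq 0$ there is a number $K(\rho,k) \geq k$, depending only on $\rho$, $k$, and $\mathbf B$, with the following property. If $L$ is $K(\rho,k)$-consistent and $X \subseteq V$ is such that $|L_x| \leq \rho$ for all $x \in X$, then $L[\sigma]$ is $k$-consistent for some $\sigma \in \prod_{x \in X} L_x$.
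\end{proposition}

\begin{proof}
We use induction on $\rho$, starting with $K(1,k) := k$. Let $\rho \geq 2$ and let $m$ be as in Proposition~\ref{prop:fans}. Define
\[ K_{2m} := k+2, \qquad K_{n-1} := K(\rho-1,K_n)+1 \quad \text{for } n=2m,\dots,1, \]
and put $K(\rho,k) := K_0$. Suppose for contradiction that $L$ is $K_0$-consistent and that no suitable $\sigma$ exists. We first turn this failure into an obstruction in the shape of a tree. We then fix variables in $2m$ rounds, and finally use the rounds to show that a minimal obstruction cannot exist.

A \emph{derivation} is a finite rooted tree with the following data. Each node $v$ has a variable $x_v \in X$, a pattern $P_v$ of rank $k+1$, and a vertex $o_v$ of $P_v$ over $x_v$. Each child $u$ of $v$ has a vertex $i_u$ of $P_v$ over $x_u$; these vertices need not be distinct from each other or from $o_v$. Starting from the leaves, we define subuniverses $U_v \subseteq L_{x_v}$ by
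\[ U_v := \{ s(o_v) \mid s \text{ is an $L$-solution of } P_v \text{ with } s(i_u) \in U_u \text{ for all children } u \text{ of } v\}. \]
If $v$ is the root, we say that the derivation \emph{derives} $U_v$ for $x_v$.

\medskip\noindent
\textbf{Claim 1.} Some derivation derives the empty set.

The set $L_x$ is derivable for $x \in X$. The sets derivable for $x$ are closed under intersection, as one sees by using a root whose pattern is a single vertex. Let $D_x$ be the least one, and suppose that all $D_x$ are non-empty.

For each $\sigma \in \prod_{x \in X} L_x$ choose a pattern $P_\sigma$ of rank $k$ without an $L[\sigma]$-solution. Let $u_1,\dots,u_n$ be its vertices over $X$, and let $u_i$ lie over $y_i$. We have $n \geq 1$ since $L$ is $k$-consistent. Let $C_\sigma$ be the constraint with scope $(y_1,\dots,y_n)$ whose relation consists of the tuples $(s(u_1),\dots,s(u_n))$ for the $L$-solutions $s$ of $P_\sigma$. These constraints form an instance $J$ over $\mathbf B$ with variable set $X$. Since $\sigma$ violates $C_\sigma$, the instance $J$ has no solution in $\prod_{x \in X} L_x$.

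Restrict the relations of $J$ to the sets $D_x$. We show that the result is a $pq$-system, which contradicts Theorem~\ref{thm:pq}. Let $P$ be a pattern of rank $k+1$ and let $o$ be a vertex of $P$ over $x \in X$. Use $P$ and $o$ at the root of a derivation, and attach a derivation of $D_y$ at every vertex over a variable $y \in X$. The derived set contains $D_x$. So for every $a \in D_x$ there is an $L$-solution of $P$ that maps $o$ to $a$ and every vertex over $y \in X$ into $D_y$.

For $P = P_\sigma$, this is the first condition for a $pq$-system. For the second, note that a step $(C_\sigma,i,i')$ of $J$ determines a link, namely $P_\sigma$ with entry $u_i$ and exit $u_{i'}$. Closed walks $p,q$ at $x$ in $J$ thus determine sequences $\mathbf p,\mathbf q$ of links, where an empty walk is represented by a single vertex. Taking for $P$ the necklace of $\mathbf p$ and $\mathbf q$, and for $o$ its clasp, we obtain a realisation of $M(p+q)+p$ from $a$ to $a$. This proves the claim.

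\medskip
Fix a derivation of the empty set with as few nodes as possible. Then
\begin{equation}\label{eq:proper}
U_v \neq L_{x_v} \quad \text{for every node } v.
\end{equation}
This is clear for the root, and any other node with $U_v=L_{x_v}$ could be deleted together with its descendants.

\medskip\noindent
\textbf{Claim 2.} There are sets $\emptyset = Y_0 \subseteq Y_1 \subseteq \dots \subseteq Y_{2m} \subseteq X$ and maps $\sigma_n \in \prod_{x \in Y_n} L_x$, each extending the previous one, such that $L[\sigma_n]$ is $K_n$-consistent, and such that for $n \geq 1$:
\begin{itemize}
\item[$(\dagger_n)$] if $P$ is a pattern of rank $k+2$, $o$ is a vertex of $P$ over $x \in X \setminus Y_n$, and $a \in L_x$, then $P$ has an $L[\sigma_{n-1}]$-solution that maps $o$ to $a$.
\end{itemize}

Suppose that $\sigma_{n-1}$ has been defined. Let $Z$ be the set of those $x \in X \setminus Y_{n-1}$ for which there are a pattern $P^x$ of rank $k+2$ and a vertex $o^x$ over $x$ such that
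\[ L'_x := \{s(o^x) \mid s \text{ is an $L[\sigma_{n-1}]$-solution of } P^x\} \]
is a proper subset of $L_x$. Then $(\dagger_n)$ holds for $Y_n := Y_{n-1} \cup Z$. For $x \notin Z$ put $L'_x := L[\sigma_{n-1}]_x$.

Let $P$ be a pattern of rank $K(\rho-1,K_n) \geq k+2$. Attach a copy of $P^x$, by its vertex $o^x$, to every vertex of $P$ over a variable $x \in Z$. The resulting star has rank $K_{n-1}$, so it has an $L[\sigma_{n-1}]$-solution, and this restricts to an $L'$-solution of $P$. Hence, $L'$ is $K(\rho-1,K_n)$-consistent. Since $|L'_x| \leq \rho-1$ for $x \in Z$, the inductive assumption gives $\tau \in \prod_{x \in Z} L'_x$ such that $L'[\tau]$ is $K_n$-consistent. For $\sigma_n := \sigma_{n-1} \cup \tau$ we have $L[\sigma_n]=L'[\tau]$, which proves the claim.

\medskip
For every node $v$ choose an $L[\sigma_{2m}]$-solution $s_v$ of $P_v$, and put $b_v := s_v(o_v)$. Call $v$ \emph{low} if $x_u \in Y_{2m}$ for all proper descendants $u$ of $v$. If $v$ is low and $u$ is a child of $v$, then $u$ is low and
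\begin{equation}\label{eq:match}
s_v(i_u) = \sigma_{2m}(x_u) = b_u.
\end{equation}
By induction from the leaves, $b_v \in U_v$ for every low node $v$.

\medskip\noindent
\textbf{Claim 3.} If $j \leq m$ and $v$ is a low node with $x_v \notin Y_{2j}$, then $E_j(L_{x_v},b_v) \subseteq U_v$.

We have just seen this for $j=0$. Suppose that it holds for some $j<m$, and let $v$ be low with $x_v \notin Y_{2j+2}$. Let $F$ be the largest subtree with root $v$ that has no node with a variable in $Y_{2j+1}$. A \emph{boundary node} is a node outside $F$ whose parent is in $F$. The variables of the boundary nodes lie in $Y_{2j+1}$. Let $\ell_1,\dots,\ell_n$ be the boundary nodes whose variables do not lie in $Y_{2j}$.

An \emph{$F$-solution} is a family $t = (t_u)_{u \in F}$ of $L[\sigma_{2j}]$-solutions of the patterns $P_u$ such that $t_u(i_{u'}) = t_{u'}(o_{u'})$ whenever $u' \in F$ is a child of $u$. For a boundary node $\ell$ with parent $u$ we write $t(\ell) := t_u(i_\ell)$. Consider the subuniverse
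\[ Q := \{(t_v(o_v),t(\ell_1),\dots,t(\ell_n)) \mid t \text{ is an $F$-solution}\} \]
of $L_{x_v} \times L_{x_{\ell_1}} \times \dots \times L_{x_{\ell_n}}$. We verify that $Q$ is a fan with base $(b_v,b_{\ell_1},\dots,b_{\ell_n})$.
\begin{itemize}
\item By~(\ref{eq:match}), the family $(s_u)_{u \in F}$ is an $F$-solution and shows that the base lies in $Q$.
\item Let $u \in F$. By $(\dagger_{2j+1})$, every value in $L_{x_u}$ for $o_u$ extends to an $L[\sigma_{2j}]$-solution of $P_u$. Working downwards from $v$, we see that $\pr_0(Q) = L_{x_v}$.
\item Let $a \in L_{x_v}$ and $\ell \in \{\ell_1,\dots,\ell_n\}$. Let $v=u_0,\dots,u_h=\ell$ be the path from $v$ to $\ell$. For $g<h$, regard $P_{u_g}$ as a link with entry $o_{u_g}$ and exit $i_{u_{g+1}}$. These links form a chain of rank $k+2$. By $(\dagger_{2j+2})$, the chain has an $L[\sigma_{2j+1}]$-solution that maps $o_v$ to $a$. It maps $i_\ell$ to $\sigma_{2j+1}(x_\ell) = b_\ell$. As in the previous item, it extends downwards to an $F$-solution.
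\end{itemize}
Now let $a \in E_{j+1}(L_{x_v},b_v)$. By~(\ref{eq:E}) there is an $F$-solution $t$ with $t_v(o_v)=a$ such that $t(\ell) \in E_j(L_{x_\ell},b_\ell)$ for all $\ell \in \{\ell_1,\dots,\ell_n\}$. For these nodes, $t(\ell) \in U_\ell$ by the inductive assumption. Every other boundary node $\ell$ has $x_\ell \in Y_{2j}$, and so $t(\ell) = \sigma_{2j}(x_\ell) = b_\ell \in U_\ell$. Working upwards through $F$, we obtain $a \in U_v$. This proves the claim.

\medskip
The root is not low, because it derives the empty set. So there is a node $v$ with $x_v \notin Y_{2m}$. Choose such a node as far from the root as possible; then it is low. Claim~3 and Proposition~\ref{prop:fans} give $L_{x_v} = E_m(L_{x_v},b_v) \subseteq U_v$, contradicting~(\ref{eq:proper}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:layers}]
Let $K := K(|B|,0)$ and $N := c_K$, and let $I$ be $N$-layered. The sets $D^N_x$ are non-empty, so Lemma~\ref{lem:two} with $u=v$ shows that every pattern of rank $K$ has a solution. In other words, the list assignment with $L_x=B$ for all $x$ is $K$-consistent. Proposition~\ref{prop:fix} with $X=V$ yields a map $\sigma \colon V \to B$ such that $L[\sigma]$ is $0$-consistent. Such a map satisfies every constraint of $I$.
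\end{proof}

\section{The Rounding}
In this section $\bB$ is a core with at least two elements whose algebra $\mathbf B$ of idempotent polymorphisms is \SDm. The input is an instance of $\Csp(\bB)$ that has an assignment violating weight at most $\eps$. We assume that every variable occurs in a constraint.

\subsection{The Semidefinite Program}
We use the basic semidefinite relaxation. Its unknowns are a probability distribution $\lambda_C$ on $B^n$ for each constraint $C$ of arity $n$, and a real vector ${\mathbf x}_a$ for each variable $x$ and each $a \in B$. For every step $(C,i,i')$ from $x$ to $y$ and all $a,b \in B$ we require
\[ \langle {\mathbf x}_a,{\mathbf y}_b \rangle = \lambda_C(\{t \mid t_i=a,\ t_{i'}=b\}). \]
The objective is to minimise $\sum_C \omega_C \eps_C$, where $\eps_C := 1-\lambda_C(R_C)$. Every assignment gives a feasible point, so the optimum is at most $\eps$.

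Both algorithms below first test whether the instance has a solution, and output one if it does. Otherwise, $\eps$ is at least the smallest weight $\omega$, and we compute a feasible point whose value is within $\omega$ of the optimum. As usual (cf.~\cite{BKrobust,DKKMMO}), we disregard numerical errors, which can be made exponentially small in polynomial time. Let $\hat\eps$ be the maximum of the computed value and $\omega$. Then $0 < \hat\eps \leq 2\eps$. We may assume that $\hat\eps$ is smaller than any given constant, since otherwise an arbitrary assignment meets the claimed bounds.

For $S \subseteq B$ put ${\mathbf x}_S := \sum_{a \in S} {\mathbf x}_a$ and $\mu_x(S) := \|{\mathbf x}_S\|^2$. Then $\mu_x$ is the marginal of $\lambda_C$ at any position where $x$ occurs. For a step $(C,i,i')$ from $x$ to $y$ we have
\begin{equation}\label{eq:dist}
\|{\mathbf x}_S - {\mathbf y}_T\|^2 = \lambda_C(t_i \in S,\ t_{i'} \notin T) + \lambda_C(t_i \notin S,\ t_{i'} \in T).
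\end{equation}
Every threshold $\theta$ with $0<\theta \leq 1/|B|$ defines a system by
\[ D_x(\theta) := \{a \mid \mu_x(a) \geq \theta\}, \qquad R_C(\theta) := \{t \in R_C \mid \lambda_C(t) \geq \theta\}. \]
Let $\delta_C(\theta) := 1-\lambda_C(R_C(\theta))$ be the mass that this system discards from $C$. Let $\nu_C(\theta)$ be the least value of $\mu_x(a)$ for $x$ in the scope of $C$ and $a \in D_x(\theta)$. Then
\[ \delta_C(\theta) = \eps_C+O(\theta), \qquad \nu_C(\theta) \geq \theta. \]

\subsection{One Layer}
\begin{lemma}\label{lem:round}
Let $0<\theta \leq \theta' \leq 1/|B|$, let $0<\gamma \leq \theta'/2$, and let $\kappa>0$. One can delete a random set of constraints in polynomial time so that the following hold.
\begin{enumerate}
\item The remaining instance satisfies \textup{(L1)} and \textup{(L2)}, with the system for $\theta$ as layer $j$ and the system for $\theta'$ as layer $j+1$.
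\item The probability that $C$ is deleted is
\[ O\bigg( \frac{\delta_C(\theta)}{\gamma} + \frac{\sqrt{\min(\gamma,\delta_C(\theta'))}}{\kappa} + \frac{\kappa}{\sqrt{\nu_C(\theta')}} \bigg). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose independently a standard Gaussian vector $\mathbf g$ and two uniformly distributed numbers $\tau,\tau' \in [0,1)$. For $x \in V$ and $S \subseteq B$ define the labels
\[ \alpha(x,S) := \lfloor \mu_x(S)/\gamma + \tau \rfloor, \qquad \beta(x,S) := \lfloor \langle {\mathbf g},{\mathbf x}_S \rangle/\kappa + \tau' \rfloor. \]
For a step $e=(C,i,i')$ let $S+e := \{t_{i'} \mid t \in R_C(\theta),\ t_i \in S\}$, and extend this notation to walks. We delete $C$ if $\delta_C(\theta)>\gamma$. We also delete $C$ if there are a step $e=(C,i,i')$, say from $x$ to $y$, and sets $S,S' \subseteq B$ such that one of the following holds:
\begin{itemize}
\item[(D1)] $\alpha(y,S+e) < \alpha(x,S)$;
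\item[(D2)] $\alpha(y,S+e) = \alpha(x,S)$ and $\beta(y,S+e) \neq \beta(x,S)$;
\item[(D3)] $S \cap D_x(\theta') \neq S' \cap D_x(\theta')$ and $\beta(x,S) = \beta(x,S')$.
\end{itemize}

We begin with the second statement. It is trivial if $\delta_C(\theta)>\gamma$, so assume that $\delta_C(\theta) \leq \gamma$. There are $O(1)$ choices for $e$, $S$, and $S'$, and we consider one of them. Put
\[ \lambda^- := \lambda_C(t_i \in S,\ t_{i'} \notin S+e), \qquad \lambda^+ := \lambda_C(t_i \notin S,\ t_{i'} \in S+e). \]
No tuple of $R_C(\theta)$ contributes to $\lambda^-$, and so
\begin{equation}\label{eq:mass}
\mu_y(S+e) = \mu_x(S) + \lambda^+ - \lambda^-, \qquad \lambda^- \leq \delta_C(\theta) \leq \gamma.
\end{equation}
Hence, (D1) has probability at most $\delta_C(\theta)/\gamma$.

The event (D2) is possible only if $\lambda^+ - \lambda^- < \gamma$. In this case $\lambda^+ < 2\gamma \leq \theta'$, so no tuple of $R_C(\theta')$ contributes to $\lambda^+$ or to $\lambda^-$. Thus, $\lambda^+ + \lambda^- \leq \min(3\gamma,\delta_C(\theta'))$. By~(\ref{eq:dist}), the probability that the two $\beta$-labels differ is at most
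\[ {\mathbb E}\,|\langle {\mathbf g},{\mathbf x}_S - {\mathbf y}_{S+e} \rangle|/\kappa \leq \sqrt{\lambda^+ + \lambda^-}/\kappa. \]
Finally, the sets in (D3) satisfy $\|{\mathbf x}_S - {\mathbf x}_{S'}\|^2 \geq \nu_C(\theta')$, and the event requires $|\langle {\mathbf g},{\mathbf x}_S - {\mathbf x}_{S'} \rangle| < \kappa$. This has probability at most $\kappa/\sqrt{\nu_C(\theta')}$.

We turn to the first statement. In the remaining instance, the label $\alpha$ does not decrease when a set is moved along a walk. If $a \in D_x(\theta')$, then $\alpha(x,\{a\})>0$, whereas the empty set has $\alpha$-label $0$. So $\{a\}+p \neq \emptyset$ for every walk $p$ starting at $x$, which is (L1).

For (L2), let $p$ and $r$ be closed walks at $x$ such that every step of $p$ occurs in $r$, and suppose that $p$ has a realisation from $a$ to $b$ in the system for $\theta'$. We may assume that $r$ is non-empty. Put $S_n := \{b\}+nr$; we have to show that $a \in S_{n_0}$. Since $B$ has $n_0$ subsets, the sequence $(S_n)_{n \geq n_0}$ is periodic, say with period $\pi$.

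Consider all the sets that occur while $S_{n_0}$ is moved along $\pi r$. The label $\alpha$ never decreases and returns to its initial value, so it is constant. As (D2) does not occur, $\beta$ is constant as well. As (D3) does not occur, all the sets that occur at a given variable $y$ have the same intersection with $D_y(\theta')$. We denote it by $T_y$.

We claim that $b \in T_x$. Let $n \geq n_0$ be a multiple of $\pi$. Then
\[ (S_n \cup \{b\})+nr = S_{2n} \cup S_n = S_n, \]
and so $\alpha(x,S_n \cup \{b\}) \leq \alpha(x,S_n)$. Since $\mu_x(b) \geq \gamma$, this forces $b \in S_n$, and hence $b \in T_x$.

Next, let $e=(C,i,i')$ be a step of $r$ from $y$ to $z$, and let $t \in R_C(\theta')$ with $t_{i'} \in T_z$. We claim that $t_i \in T_y$. Let $S$ and $S+e$ be the sets before and after an occurrence of $e$. If $t_i \notin T_y$, then $t_i \notin S$ and $t_{i'} \in S+e$, so $\lambda^+ \geq \theta' \geq 2\gamma$ in~(\ref{eq:mass}). Then $\mu_z(S+e) \geq \mu_y(S)+\gamma$, contrary to the fact that $\alpha$ is constant.

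Following the realisation of $p$ backwards from $b$, we conclude that $a \in T_x \subseteq S_{n_0}$.
\end{proof}

\subsection{Polynomial Loss}
\begin{theorem}\label{thm:poly}
Let $\bB$ be a structure such that $\Pol(\bB)$ satisfies $\QKK(n)$ for some $n$. Then there is a $k$ such that $\Csp(\bB)$ has loss $O(\eps^{1/k})$.
\end{theorem}

\begin{proof}
We may assume that $\bB$ is a core with at least two elements. Then $\mathbf B$ is \SDj\ by Theorem~\ref{thm:known}. Let $N$ be as in Theorem~\ref{thm:layers}, and put
\[ k := 5N+1, \qquad \eta := \hat\eps^{1/k}, \qquad \theta_j := \eta^{5(N-j)+1} \quad \text{for } j \in \{0,\dots,N\}. \]
We may assume that $\eta \leq 1/|B|$. For each $j<N$ apply Lemma~\ref{lem:round} with
\[ \theta = \theta_j, \qquad \gamma = \theta_j/\eta, \qquad \kappa = \sqrt{\gamma}/\eta, \qquad \theta' = \theta_{j+1} = \gamma/\eta^4. \]
Since $\gamma \geq \eta^{5N}$, each application deletes $C$ with probability $O(\eps_C\eta^{-5N}+\eta)$. The expected weight of all deleted constraints is therefore $O(\hat\eps\eta^{-5N}+\eta) = O(\eta) = O(\eps^{1/k})$.

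Conditions (L1) and (L2) are preserved when further constraints are deleted, so the constraints that survive all applications form an $N$-layered instance. By Theorem~\ref{thm:layers} it has a solution, and we can find one in polynomial time.
\end{proof}

\subsection{Logarithmic Loss}
For structures of bounded width, we apply Lemma~\ref{lem:round} with $\theta=\theta'$. In contrast to~\cite{BKrobust}, we need no gap around the threshold whose width grows with $1/\eps$, because the probability of a deletion decays geometrically with the distance from the threshold.

\begin{theorem}\label{thm:log}
Let $\bB$ be a structure that pp-constructs none of the structures $\bZ_p$. Then $\Csp(\bB)$ has loss $O(1/\log(1/\eps))$.
\end{theorem}

\begin{proof}
Again we may assume that $\bB$ is a core with at least two elements, and $\mathbf B$ is \SDm\ by Theorem~\ref{thm:known}. Choose $\theta$ uniformly among the $\Omega(\log(1/\hat\eps))$ powers of two in the interval $[\sqrt{\hat\eps},1/|B|]$. Apply Lemma~\ref{lem:round} with $\theta'=\theta$, $\gamma=\theta/2$, and $\kappa=\sqrt{\theta}$.

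We first show that the remaining instance has a solution. It is $N$-layered for every $N$, with all layers equal to the system for $\theta$. Apply Lemma~\ref{lem:two}, with $u=v$, to single constraints and to necklaces of rank $1$. It shows that $\pr_i(R_C(\theta)) = D_{x_i}(\theta)$ for every constraint and position. It also shows that $M(p+q)+p$ has a realisation from $a$ to $a$ for all closed walks $p,q$ at $x$ and all $a \in D_x(\theta)$. Now replace each $D_x(\theta)$ and each $R_C(\theta)$ by the subuniverse that it generates. Both properties are retained, since term operations can be applied to tuples and to realisations of a fixed walk. So Theorem~\ref{thm:pq} applies, and we can find a solution in polynomial time.

It remains to estimate the deleted weight. Since $\min(1,z) \leq \sqrt z$, for fixed $\theta$ the probability that $C$ is deleted is $O(\sqrt{\delta_C(\theta)/\theta}+\sqrt{\theta/\nu_C(\theta)})$. Up to a constant factor, this is at most
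\[ \sqrt{\frac{\eps_C}{\theta}} \; + \sum_{t \colon \lambda_C(t)<\theta} \sqrt{\frac{\lambda_C(t)}{\theta}} \; + \sum_{x,a \colon \mu_x(a) \geq \theta} \sqrt{\frac{\theta}{\mu_x(a)}}, \]
where $x$ ranges over the scope of $C$. For a fixed tuple $t$, or a fixed pair $(x,a)$, the sum of its contributions over all powers of two $\theta$ is bounded by $\sum_{i \geq 0} 2^{-i/2}$. So the two sums have expectation $O(1/\log(1/\hat\eps))$. By concavity, the weighted average of the first term over all constraints is at most $\sqrt{\hat\eps/\theta} \leq \hat\eps^{1/4}$. The theorem follows.
\end{proof}

\section{Separations}
The lower bounds in this section are known; we explain how they combine with our algorithms.

\subsection{Transferring Hardness}
The following lemma is essentially due to Dalmau and Krokhin~\cite{DKrobust}. We include a proof for the formulation with pp-constructions. Some care is needed because equality need not be a relation of $\bB$.

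\begin{lemma}\label{lem:hard}
Let $\bA$ be $\bH$ or one of the structures $\bZ_p$, and suppose that $\bB$ pp-constructs $\bA$. If $\Csp(\bB)$ has loss $g$, then $\Csp(\bA)$ has loss $O(g)$.
\end{lemma}

\begin{proof}
We may assume that $\bB$ is a core. Let $\xi \colon \Pol(\bB) \to \Pol(\bA)$ be minor-preserving. Given an instance of $\Csp(\bA)$, we introduce a variable $z_b$ for each $b \in B$, and a variable $(v,f)$ for each variable $v$ and each $f \in B^A$. If $f$ is constant with value $b$, then $(v,f)$ stands for $z_b$. Every constraint is replaced by a gadget of bounded size, among whose constraints its weight is divided equally.
\begin{itemize}
\item For a constraint $((v_1,v_2,v_3),R)$, take a copy of the power $\bB^R$. Use the variable $(v_i,f)$ for the element $f \circ \pr_i$, and new variables for the other elements. This is well defined: all binary projections of $R$ on distinct coordinates equal $A^2$, so $f \circ \pr_i = f' \circ \pr_{i'}$ only if $(i,f)=(i',f')$ or if $f=f'$ is constant.
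\item For a constraint $(v,\{a\})$, take a copy of $\bB$ on the variables $z_b$. For each $f \in B^A$, take another such copy in which $z_{f(a)}$ is replaced by $(v,f)$.
\end{itemize}
An assignment $s$ for the given instance yields the assignment $z_b \mapsto b$, $(v,f) \mapsto f(s(v))$. It extends to the new variables so that the gadgets of all satisfied constraints are satisfied.

Conversely, let $s'$ be an assignment for the new instance, and define $F_v \colon B^A \to B$ by $F_v(f) := s'(v,f)$. If $F_v$ is a polymorphism, with arguments indexed by $A$, put $s(v) := \xi(F_v)(\mathrm{id}_A)$; otherwise choose $s(v)$ arbitrarily. We check that $s$ satisfies every constraint whose gadget is satisfied by $s'$. For a ternary constraint, $F_{v_1},F_{v_2},F_{v_3}$ are the minors of a polymorphism $F \colon B^R \to B$ along the three projections. So $(s(v_1),s(v_2),s(v_3))$ is obtained by applying $\xi(F)$ to the tuples of $R$, and lies in $R$. For a unary constraint, each copy of $\bB$ defines an automorphism, and two permutations that agree outside one point are equal. Hence, $F_v(f) = h(f(a))$ for the automorphism $h(b) := s'(z_b)$, and $s(v) = \xi(h)(a) = a$.
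\end{proof}

\subsection{The Final Picture}
\begin{theorem}\label{thm:main}
Let $\bB$ be a finite structure with a finite relational signature. Then exactly one of the following cases applies.
\begin{enumerate}
\item $\bB$ pp-constructs neither $\bH$ nor any $\bZ_p$. Then $\Csp(\bB)$ has loss $O(\eps^{1/k})$ for some $k$.
\item $\bB$ pp-constructs $\bH$, but no $\bZ_p$. Then $\Csp(\bB)$ has loss $O(1/\log(1/\eps))$. If the Unique Games Conjecture holds and $\mathrm{NP} \not\subseteq \mathrm{BPP}$, it does not have loss $o(1/\log(1/\eps))$.
\item $\bB$ pp-constructs some $\bZ_p$. If $\mathrm{NP} \not\subseteq \mathrm{BPP}$, then $\Csp(\bB)$ does not have loss $o(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The upper bounds follow from Theorems~\ref{thm:known}, \ref{thm:poly}, and~\ref{thm:log}. By Lemma~\ref{lem:hard}, it suffices to have the lower bounds for $\bH$ and $\bZ_p$.

Guruswami and Zhou~\cite{GZ} proved that, under the Unique Games Conjecture, there is a $c>0$ such that for every small $\eps>0$ it is NP-hard to distinguish Horn-3SAT instances that are $(1-\eps)$-satisfiable from those that are at most $(1-c/\log(1/\eps))$-satisfiable. This applies to $\Csp(\bH)$, since a Horn clause with at most three literals can be expressed by at most two constraints over $\bH$. H{\aa}stad~\cite{Hastad} proved that for every small $\eps>0$ it is NP-hard to distinguish instances of $\Csp(\bZ_p)$ that are $(1-\eps)$-satisfiable from those that are at most $(1/p+\eps)$-satisfiable.
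\end{proof}

\section{Concluding Remarks}
\label{sect:concl}
The case of Theorem~\ref{thm:main} that applies to $\bB$ depends only on the minor equivalence class of $\Pol(\bB)$. All three cases occur among the clones of self-dual operations. In the notation of~\cite{BVZ}, the third case consists of the bottom class and the classes of ${\mathbf L}_3$ and $\mathbf{TL}_2$, and the second consists of the classes of $\mathbf W$ and $\mathbf Q$. All other classes have J\'onsson chains and belong to the first case.

For a structure to which the earlier results on polynomial loss do not apply, consider $(\{0,1,2\};S,\{0\},\{1\},\{2\})$, where
\[ S := \{(x,y,z) \in \{0,1\} \times \{1,2\}^2 \mid x=0 \Rightarrow y \neq z\}. \]
Cycles of odd length $n$ pp-define the relation $\{0,1\}^n \setminus \{(0,\dots,0)\}$, so there is no near unanimity polymorphism. The structure also pp-defines the disequality relation on $\{1,2\}$, so it does not have tree duality. On the other hand, $\QKK(7)$ is witnessed by any operations with the following restrictions to two-element subsets.
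\begin{center}
\small
\begin{tabular}{l|ccccccc}
& $d_0=d_1$ & $d_2$ & $d_3$ & $d_4$ & $d_5$ & $d_6$ & $d_7$ \\ \hline
$\{0,1\}$ & $x$ & $x \vee y$ & $x \vee y \vee z$ & $x \vee y \vee z$ & $x \vee y \vee z$ & $z \vee (x \wedge y)$ & $z$ \\
other pairs & $x$ & $x$ & $x$ & $\maj(x,y,z)$ & $z$ & $z$ & $z$
\end{tabular}
\end{center}

The number $k$ in Theorem~\ref{thm:poly} comes from the nested recursion in Proposition~\ref{prop:fix}, and we have made no attempt to keep it small. The natural next step is to look inside the first case of the trichotomy.

\begin{question}
Assume the Unique Games Conjecture. Which numbers occur as the supremum of all $c$ such that $\Csp(\bB)$ has loss $O(\eps^c)$? For structures that contain the equality relation, which minor conditions determine this number?
\end{question}

\begin{thebibliography}{99}

\bibitem{BKwidth}
L.~Barto and M.~Kozik. Constraint satisfaction problems solvable by local consistency methods. \emph{J. ACM}, 61(1), 2014.

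\bibitem{BKrobust}
L.~Barto and M.~Kozik. Robustly solvable constraint satisfaction problems. \emph{SIAM J. Comput.}, 45(4):1646--1669, 2016.

\bibitem{BKW}
L.~Barto, M.~Kozik, and R.~Willard. Near unanimity constraints have bounded pathwidth duality. In \emph{Proceedings of LICS}, 2012.

\bibitem{wonderland}
L.~Barto, J.~Opr\v{s}al, and M.~Pinsker. The wonderland of reflections. \emph{Israel J. Math.}, 223(1):363--398, 2018.

\bibitem{trees}
M.~Bodirsky, J.~Bul\'in, F.~Starke, and M.~Wernthaler. The smallest hard trees. arXiv:2205.07528, 2022.

\bibitem{BVZ}
M.~Bodirsky, A.~Vucaj, and D.~Zhuk. The lattice of clones of self-dual operations collapsed. arXiv:2109.01371, 2021.

\bibitem{Bulatov}
A.~A. Bulatov. A dichotomy theorem for nonuniform CSPs. In \emph{Proceedings of FOCS}, 2017.

\bibitem{CMM}
M.~Charikar, K.~Makarychev, and Y.~Makarychev. Near-optimal algorithms for maximum constraint satisfaction problems. \emph{ACM Trans. Algorithms}, 5(3), 2009.

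\bibitem{DKKMMO}
V.~Dalmau, M.~Kozik, A.~Krokhin, K.~Makarychev, Y.~Makarychev, and J.~Opr\v{s}al. Robust algorithms with polynomial loss for near-unanimity CSPs. \emph{SIAM J. Comput.}, 48(6):1763--1795, 2019.

\bibitem{DKmaj}
V.~Dalmau and A.~Krokhin. Majority constraints have bounded pathwidth duality. \emph{European J. Combin.}, 29(4):821--837, 2008.

\bibitem{DKrobust}
V.~Dalmau and A.~Krokhin. Robust satisfiability for CSPs: hardness and algorithmic results. \emph{ACM Trans. Comput. Theory}, 5(4), 2013.

\bibitem{GZ}
V.~Guruswami and Y.~Zhou. Tight bounds on the approximability of almost-satisfiable Horn SAT and exact hitting set. \emph{Theory Comput.}, 8:239--267, 2012.

\bibitem{Hastad}
J.~H{\aa}stad. Some optimal inapproximability results. \emph{J. ACM}, 48(4):798--859, 2001.

\bibitem{HM}
D.~Hobby and R.~McKenzie. \emph{The Structure of Finite Algebras}. Contemporary Mathematics 76, American Mathematical Society, 1988.

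\bibitem{KKMM}
A.~Kazda, M.~Kozik, R.~McKenzie, and M.~Moore. Absorption and directed J\'onsson terms. In \emph{Don Pigozzi on Abstract Algebraic Logic, Universal Algebra, and Computer Science}, Springer, 2018.

\bibitem{KK}
K.~A. Kearnes and E.~W. Kiss. The shape of congruence lattices. \emph{Mem. Amer. Math. Soc.}, 222(1046), 2013.

\bibitem{Khot}
S.~Khot. On the power of unique 2-prover 1-round games. In \emph{Proceedings of STOC}, 2002.

\bibitem{Kozik}
M.~Kozik. Solving CSPs using weak local consistency. \emph{SIAM J. Comput.}, 50(4):1263--1286, 2021.

\bibitem{KOTYZ}
G.~Kun, R.~O'Donnell, S.~Tamaki, Y.~Yoshida, and Y.~Zhou. Linear programming, width-1 CSPs, and robust satisfaction. In \emph{Proceedings of ITCS}, 2012.

\bibitem{LT}
B.~Larose and P.~Tesson. Universal algebra and hardness results for constraint satisfaction problems. \emph{Theoret. Comput. Sci.}, 410(18):1629--1647, 2009.

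\bibitem{Zhuk}
D.~Zhuk. A proof of the CSP dichotomy conjecture. \emph{J. ACM}, 67(5), 2020.

\bibitem{Zwick}
U.~Zwick. Finding almost-satisfying assignments. In \emph{Proceedings of STOC}, 1998.

\end{thebibliography}

\end{document}
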